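\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\newcommand{\B}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Gt}{\widetilde\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Geodesic powering and Hilbert--Schmidt stability]{Geodesic powering and flexible Hilbert--Schmidt stability of $p$-adic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
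We prove that every cocompact lattice in $PGL_d(F)$, with $F$ a non-archimedean local field and $d\ge4$, is flexibly stable in the normalized Hilbert--Schmidt norm, with a linear rate. To our knowledge these are the first infinite residually finite Kazhdan groups known to be flexibly stable in this norm. The proof applies the geodesic powering of Kaufman and Parzanchevski to an almost flat unitary connection on the Bruhat--Tits building. The new fiber at a vertex consists of the almost parallel sections over its link in the power-complex, and the new curvature is small enough in the Schatten $4$-norm to be corrected linearly. As an application, certain finite central extensions of these lattices are not hyperlinear.
\end{abstract}
\maketitle

\section{Introduction}

A finitely presented group is \emph{Hilbert--Schmidt stable} if unitary matrices which nearly satisfy its relations, in the normalized Hilbert--Schmidt norm, are always near matrices which satisfy them exactly. Becker and Lubotzky \cite{BL} showed that an infinite residually finite group with property (T) is never stable: removing one row and one column from a large irreducible representation causes damage which cannot be repaired. They proposed to allow a change of $o(n)$ in the dimension $n$, and the resulting notion is called \emph{flexible} stability. Whether higher rank lattices, or any infinite residually finite Kazhdan groups, are flexibly stable was left open. Cohomological obstructions were found in \cite{ISW}, and Dogon \cite{Dog} showed that a positive answer for $Sp_{2g}(\mathbb Z)$ would produce a non-hyperlinear group.

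The main difficulty is that the normalized norm is not submultiplicative. Write $\|\cdot\|$ for the unnormalized Hilbert--Schmidt norm. De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} used the vanishing of second cohomology to correct a defect whose norm $\|\cdot\|$ is below an absolute constant. Flexible stability concerns defects of norm $o(\sqrt n)$, and for these the quadratic terms of the correction can be as large as the linear ones. Nonlinear corrections are available for a different problem, that of repairing a near-covering of a large complex \cite{DM,DD,FL}, but there the defect sits on a small set of cells.

Our correction uses the \emph{geodesic powering} of Kaufman and Parzanchevski \cite{KP}. They join two vertices of a building when they are the ends of a geodesic of length $r$. The links of the resulting complex are flag complexes of free modules over a finite local ring, whose quality does not deteriorate with $r$, while averaging along geodesics mixes exponentially fast. We regard an almost representation as a connection on the building, and rebuild each of its fibers from the corresponding link in the power-complex. This loses a power of $r$ and gains much more.

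It costs nothing to allow projective representations. Let $\Gamma=\langle S\mid R\rangle$ be a finite presentation, and let $\Gt$ be a central extension of $\Gamma$ by the circle group $\mathbb T$. After the generators are lifted to $\Gt$, each $w\in R$ evaluates to a scalar $\chi(w)$. For $\pi\colon S\to U(n)$ put
\[
E(\pi)=\sum\nolimits_{w\in R}\|\pi(w)-\chi(w)I\|^2 .
\]

\begin{thm*}[Main theorem]
Let $F$ be a non-archimedean local field, $d\geq4$, and $\Gamma=\langle S\mid R\rangle$ a cocompact lattice in $PGL_d(F)$. There is a constant $C$ such that for every $\Gt$, every $n$ and every $\pi\colon S\to U(n)$, there are $N\geq0$ and $\rho\colon S\to U(N)$ with
\[
E(\rho)=0,\qquad |N-n|\le C\,E(\pi),\qquad \sum\nolimits_{s\in S}\|\pi(s)-\rho(s)\|^2\le C\,E(\pi),
\]
where the smaller matrices are padded by zeros. In particular, $\Gamma$ is flexibly Hilbert--Schmidt stable.
\end{thm*}

In normalized terms, a defect $\delta$ is repaired at distance $O(\delta)$, in dimension $(1+O(\delta^2))n$. When $\chi=1$ one may add trivial summands to get $N\ge n$. The theorem says nothing about $d=3$, or about lattices in real Lie groups.

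\subsection{Traps and geodesic averaging}

For a genuine representation, property (T) spreads every matrix out along long geodesics. An almost representation may instead contain \emph{traps}: almost invariant subspaces in which the defect is dense, and from which it escapes only slowly. The traps have to be cut out, and the cut creates new defects, which might fall into other traps. In §\ref{sec:traps} we construct a cut for which this does not happen. Its starting point is an operator version of Kun's procedure of smoothing and rounding \cite{Kun}, together with Connes' random threshold \cite{Con}.

The power of a connection is constructed in §\ref{sec:power}. We take a spectral projection of an averaged kernel, as in the stability theorems for amenable groups \cite{GH,DOT}, and control the kernel by random fillings in the spirit of \cite{Gro}. Paying for a moderate loss by exponential decay is modeled on Lafforgue's work \cite{Laf}. In §\ref{sec:proof} we finish with a quantitative form of the linear correction of \cite{DGLT}.

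\subsection{Applications}

Stability turns the absence of finite quotients into the absence of approximations; this route is taken in \cite{DGLT,Dog,GT}. In §\ref{sec:app} we combine it with an argument of Deligne.

\begin{cor*}[Cor.\ \ref{cor:rf} and \ref{cor:hyp}]
A finite central extension of a cocompact lattice in $PGL_d(F)$, $d\ge4$, is hyperlinear only if it is residually finite. For every prime $p\equiv1\pmod 4$, some cocompact lattice in $PGL_d(\mathbb Q_p)$ has a finite central extension which is not hyperlinear.
\end{cor*}

\section{Definitions}

\subsection{$\widetilde A$-complexes}

Let $\cO$ be the ring of integers of $F$, $\varpi$ a uniformizer and $q=|\cO/\varpi\cO|$. The vertices of the building $\B$ of $G=PGL_d(F)$ are the homothety classes of $\cO$-lattices in $F^d$. Two classes are adjacent if they have representatives with $\varpi L\subsetneq L'\subsetneq L$, and $\B$ is the clique complex of this graph. It is contractible, and its vertices have types in $\mathbb Z/d\mathbb Z$.

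Until §\ref{subsec:end} we assume that $\Gamma$ is torsion-free and preserves types. It then acts freely on $\B$, with finite quotient $Y$. We order the vertices of each simplex by type. The letters $C,c$ and the symbol $O(\cdot)$ denote positive constants depending only on $\Gamma$, and $\|\cdot\|_p$ is the unnormalized Schatten norm, so that $\|\cdot\|=\|\cdot\|_2$.

\subsection{Connections}

\begin{defn}
A \emph{connection} $U$ of dimension $n$ consists of $n$-dimensional Hilbert spaces $V_x$ for $x\in\B(0)$, a unitary action of $\Gt$ on $\bigsqcup V_x$ which covers its action on the vertices and in which $\mathbb T$ acts by scalar multiplication, and equivariant unitaries $U_{xx'}=U_{x'x}^*\colon V_{x'}\to V_x$ for adjacent $x,x'$. Its \emph{curvature} is $\Theta(x,x',x'')=U_{xx'}U_{x'x''}U_{x''x}-1$. We write $\|\Theta\|_p^p$ for the sum of $\|\Theta(\sigma)\|_p^p$ over the triangles of $Y$, and $E=E(U)=\|\Theta\|^2$. We call $U$ \emph{flat} if $E=0$.
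\end{defn}

For a path $\gamma=(x_0,\dots,x_k)$ put $U_\gamma=U_{x_0x_1}\cdots U_{x_{k-1}x_k}$. Since $\B$ is simply connected, two paths of length at most $k$ with the same ends satisfy
\begin{equation}\label{eq:stokes}
\|U_\gamma-U_{\gamma'}\|_p=O_k(\|\Theta\|_p).
\end{equation}

\begin{defn}
Connections $U,U'$ are \emph{$\delta$-close} if there are equivariant contractions $J_x\colon V_x\to V'_x$ for which $\|1-J_x^*J_x\|$, $\|1-J_xJ_x^*\|$ and $\|J_xU_{xx'}-U'_{xx'}J_{x'}\|$ are all at most $\delta$.
\end{defn}

Closeness satisfies the triangle inequality, and the dimensions of $\delta$-close connections differ by at most $\delta^2$.

Fix a spanning tree of $Y$ and lift it to $\B$. Transport along the lift, followed by the action of $\Gt$, identifies every $V_x$ with $\mathbb C^n$ up to a scalar. Hence $\operatorname{End}(V_x)=M_n$ for all $x$, and every oriented edge $e$ of $Y$ gives a unitary $U_e$, defined up to a scalar, with $\Ad U_e=1$ on the tree. The edges generate $\Gamma$. Two words in the edges which are equal in $\Gamma$ become, after tree edges are inserted, two paths in $\B$ with the same ends.

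\subsection{Geodesic powering}

A path $L_0\subset L_1\subset\dots\subset L_t$ with $[L_{i+1}:L_i]=q$ is \emph{ascending}. It is a \emph{geodesic} if $L_t/L_0$ is cyclic. The reverse of such a geodesic is a \emph{descending} geodesic. The following is contained in \cite[§3.1]{KP}, and has a dual version for descending paths.

\begin{fact}\label{fact:geo}
An ascending path is a geodesic iff every two consecutive edges of it form one. The ascending edges entering $L$ correspond to the hyperplanes of $L/\varpi L$, and those leaving $L$ to its lines; two of them form a geodesic iff the line is not in the hyperplane. The ascending geodesics of length $t$ from $L$ correspond to the free submodules of rank one in $\varpi^{-t}L/L$.
\end{fact}

Two vectors which are independent modulo $\varpi$ extend to a basis. Thus $G$ is transitive on pairs of ascending (or descending) geodesics of length $t$ with a common origin and different first edges.

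The link of $x=[L]$ in the geodesic $r$-power of $\B$ is the complex of flags of free submodules of $\varpi^{-r}L/L$. We parametrize it by lines in $F^d$. For lines $\ell_1,\ell_2,\ell_3$ and $I=(i_1,i_2,i_3)\in\{0,\dots,r\}^3$, let
\begin{equation}\label{eq:cube}
\Lambda_x(I)=L+\varpi^{-i_1}(L\cap\ell_1)+\varpi^{-i_2}(L\cap\ell_2)+\varpi^{-i_3}(L\cap\ell_3).
\end{equation}
If the lines are independent modulo $\varpi$, the seven nonzero corners of this cube are vertices of the link; this is where $d\geq4$ enters. Changing a coordinate of $I$ by one, or replacing $x$ by a neighbor, moves the vertex $\Lambda_x(I)$ by at most one edge. We always delete stationary steps from paths. Let $\nu_x$ be the $GL(L)$-invariant probability measure on lines. For adjacent $x,x'$ we have $\nu_x\le C\nu_{x'}$.

\subsection{Sums of squares}

The group $\Gamma$ has property (T). Let $\Delta=1-\mu\in\mathbb R\Gamma$, where $\mu$ gives mass $\frac12$ to the identity and spreads the rest uniformly over the oriented edges of $Y$. Let $\Delta_2=\delta\delta^*+\delta^*\delta$ be the Laplacian on $2$-cochains of $\B$, viewed as a matrix over $\mathbb C\Gamma$.

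\begin{fact}\label{fact:sos}
For some $0<\kappa<1$, the element $\Delta^2-\kappa\Delta$ is a sum of hermitian squares in $\mathbb R\Gamma$, and $\Delta_2-\kappa$ is a sum of hermitian squares of matrices over $\mathbb C\Gamma$.
\end{fact}

The first assertion is Ozawa's theorem \cite{Oza}. For the second, since $d-1\geq3$ we have $H^2(\Gamma,V)=0$ for every unitary representation $V$ (\cite{Gar,Cas,GO} and Shapiro's lemma; see also \cite[Thm.\ 1]{BS}). So $\Delta_2$ has no kernel in any unitary representation, and is therefore invertible over $C^*(\Gamma)$. The assertion then follows from \cite{BN}.

\section{Removing the traps}\label{sec:traps}

Fix a connection $U$ with $E>0$. Let $m$ be a large integer, to be chosen in terms of $\Gamma$ alone, and put
\[
\eps=(1-\kappa/2)^{m/40},\qquad r=8m^4 .
\]
We write $A\lesssim B$ for $A\le Cm^CB$. Note that $\eps$ is smaller than any fixed negative power of $m$.

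Let $TX=\frac12X+\frac12\Ex_eU_eXU_e^*$, acting on $M_n$. It is unital, completely positive and self-adjoint, with $0\le T\le1$. Put
\[
\|\nabla X\|^2=\langle(1-T)X,X\rangle=\tfrac14\Ex_e\|[U_e,X]\|^2\le\|X\|^2,\qquad \Phi=T^m .
\]
Thus $\Phi X=\Ex_uX_u$, where $X_u=uXu^*$ and $u$ is a random product of at most $m$ of the $U_e$. We have $\|X_u-X\|\le Cm\|\nabla X\|$.

Let $f\in M_n$ be the sum of $(U_\gamma-U_{\gamma'})^*(U_\gamma-U_{\gamma'})$ over all pairs of paths with the same ends and of length at most $k_0$, modulo $\Gamma$. The constant $k_0\geq2$ depends only on $\Gamma$, and is large enough to include the finitely many pairs used in the proofs of Lemma \ref{lem:smooth} and Proposition \ref{prop:mix}. Then $\|f\|_\infty\le C$ and $\Tr f\le CE$. Define
\[
h=\sum\nolimits_{t\ge0}(1-\eps^3)^t\,T^tf,\qquad [X]^2=\Tr h(XX^*+X^*X),
\]
and the spectral projections $\Pi=\one[h\le\eps^{30}]$ and $\Pi'=\one[f\le m^{-3}]$. We have
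\begin{equation}\label{eq:h}
f\le h,\qquad T^th\le(1-\eps^3)^{-t}h,\qquad \Tr(1-\Pi)\le C\eps^{-33}E,\qquad \Tr(1-\Pi')\lesssim E .
\end{equation}

\begin{lem}\label{lem:smooth}
For $A,X\in M_n$:
\begin{enumerate}
\item $\|\nabla\Phi X\|\le\eps^{20}\|\nabla X\|+C\min\big([X],\|X\|_\infty\sqrt E\big)$;
\item $[\Phi X]\le(1-\eps^3)^{-m/2}[X]$;
\item $\|\Phi(AX)-\Phi(A)X\|$ and $\|\Phi(XA)-X\Phi(A)\|$ are at most $Cm\|A\|_\infty\|\nabla X\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (3) follows from the bound on $\|X_u-X\|$. Part (2) follows from \eqref{eq:h} and the Kadison--Schwarz inequality $\Phi(X)\Phi(X)^*\le\Phi(XX^*)$.

For (1), lift the first identity of Fact \ref{fact:sos} to words in the edges. It then holds up to a fixed real combination of differences $w-w'$ of words which are equal in $\Gamma$. For such a pair let $X'=\Ad(U_w)X$ and $X''=\Ad(U_{w'})X$. Then $\|X'-X''\|\le C\omega$, where $\omega^2=\Tr f(XX^*+X^*X)$. Since $\|X'\|=\|X''\|$,
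\[
\operatorname{Re}\langle X'-X'',X\rangle=\operatorname{Re}\langle X'-X'',X-X''\rangle-\tfrac12\|X'-X''\|^2=O(\omega\|\nabla X\|+\omega^2).
\]
Hence $\|(1-T)X\|^2\ge\frac\kappa2\|\nabla X\|^2-C\omega^2$, and
\[
\|\nabla TX\|^2\le\|\nabla X\|^2-\|(1-T)X\|^2\le(1-\kappa/2)\|\nabla X\|^2+C\omega^2 .
\]
Iterate this $m$ times. By Kadison--Schwarz, the value of $\omega^2$ at $T^tX$ is at most $\Tr T^t(f)(XX^*+X^*X)$. For $t\le m$ this is bounded both by $2[X]^2$ and by $C\|X\|_\infty^2E$.
\end{proof}

We now construct the cut. Part (2) below says that an almost invariant matrix which survives the cut lives in $\Pi$. Part (3) says that the cut does not disturb such matrices.

\begin{prop}\label{prop:cut}
There is a projection $z\le\Pi'$ in $M_n$ with the following properties.
\begin{enumerate}
\item $\Tr(1-z)\le\eps^{-40}E$ and $\|\nabla z\|^2\lesssim E$.
\item Every hermitian $\beta=z\beta z$ satisfies $\|\beta\|\le2\|\Pi\Phi(\beta)\Pi\|+Cm\|\nabla\beta\|$.
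\item If $\|X\|_\infty\le1$ and $Z=z\Phi(\Pi X\Pi)z$, then $\|\nabla Z\|+\|f^{1/2}Z\|\lesssim\eps^{1/2}(\sqrt E+\|X\|)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Construction.} Let $j=\lceil\log_2m\rceil$ and $\theta_k=5^{k-j-1}/100$ for $0\le k\le j+1$, so that $\theta_0^{-1}\lesssim1$. Put $z_0=\one[\Phi(\Pi)>1-\theta_0]$, and for $k\le j$ put
\[
W_k=\Pi z_k\Pi,\qquad a_k=\Pi'\Phi(W_k)\Pi',\qquad z_{k+1}=\one[a_k>t_k],
\]
with thresholds $t_k\in[1-5\theta_k,1-4\theta_k]$ to be chosen. We shall take $z=z_{j+1}$. Since $z_{k+1}\le\Pi'$ and $a_k\le\Pi'\Phi(\Pi)\Pi'$, for all $k$ we have
\begin{equation}\label{eq:inv}
z_k\Phi(\Pi)z_k\ge(1-\theta_k)z_k .
\end{equation}
Moreover $\theta_0\Tr(1-z_{k+1})\le\Tr(1-a_k)\le\Tr(1-\Pi')+\Tr(1-\Pi)+\Tr(1-z_k)$. As $(3/\theta_0)^{j+3}=e^{O(\log^2m)}$, the traces of $1-z_k$, $1-W_k$ and $1-a_k$ are all at most $\eps^{-40}E$. In particular $\|\nabla W_k\|\le\|1-W_k\|\le\eps^{-20}\sqrt E$. By Lemma \ref{lem:smooth}(1), and since $\|a_k-\Phi(W_k)\|\lesssim\sqrt E$, we get $\|\nabla a_k\|\lesssim\sqrt E$.

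Next we count the eigenvalues of $a_k$ in the window $\mathcal W=[1-6\theta_k,1-3\theta_k]$. Let $\bar a=\Ex_u\Pi_uz_k\Pi_u$, so that $\|a_k-\bar a\|\lesssim\|\nabla z_k\|+\sqrt E$. By operator convexity of the square and \eqref{eq:inv},
\[
z_k\bar az_k=\Ex_u(z_k\Pi_uz_k)^2\ge(1-2\theta_k)z_k .
\]
Also $(1-z_k)\bar a(1-z_k)\le\frac14$, because $\|z_k\Pi_u(1-z_k)\|_\infty\le\frac12$. By the min-max principle, the spectrum of $\bar a$ lies in $[0,\frac14]\cup[1-2\theta_k,1]$. The Hoffman--Wielandt inequality now shows that the number $N_k$ of eigenvalues of $a_k$ in $\mathcal W$ satisfies $N_k\lesssim\|\nabla z_k\|^2+E$.

Choose $t_k$ uniformly at random, and work in an eigenbasis of $a_k$, with eigenvalues $\lambda_i$. Then $\|[U_e,z_{k+1}]\|^2$ is the sum of $|(U_e)_{ii'}|^2$ over the pairs $\lambda_i,\lambda_{i'}$ separated by $t_k$. A pair is separated with probability at most $|\lambda_i-\lambda_{i'}|/\theta_k$, and at most the square of this if neither value is in $\mathcal W$. By Cauchy--Schwarz,
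\begin{equation}\label{eq:kun}
\Ex\|\nabla z_{k+1}\|^2\lesssim\|\nabla a_k\|^2+\|\nabla a_k\|\sqrt{N_k}\lesssim E+\sqrt E\,\|\nabla z_k\| .
\end{equation}

We also approximate the threshold by a polynomial. Let $D=\lceil\eps^{-2}\rceil$ and
\[
b_k(\lambda)=\sum\nolimits_{i>t_kD}\binom Di\lambda^i(1-\lambda)^{D-i}.
\]
By Hoeffding's inequality, $|b_k(\lambda)-\one[\lambda>t_k]|\le e^{-2D(\lambda-t_k)^2}$. For $\lambda\in\mathcal W$ the square of this bound has mean $\lesssim D^{-1/2}$. For $\lambda\notin\mathcal W$ the difference is at most $e^{-2D\theta_k^2}$, and also at most $D(1-\lambda)$. Therefore
\begin{equation}\label{eq:bern}
\Ex\|z_{k+1}-b_k(a_k)\|^2\lesssim\eps N_k+De^{-2D\theta_k^2}\Tr(1-a_k)\lesssim\eps(N_k+E).
\end{equation}
Fix $t_k$ for which the quantities in \eqref{eq:kun} and \eqref{eq:bern} are both at most three times their means.

\emph{Proof of (1).} The numbers $\xi_k=1+\|\nabla z_k\|^2/E$ satisfy $\xi_{k+1}\le Cm^C\sqrt{\xi_k}$ and $\xi_0=e^{O(m)}$. Since $2^j\ge m$, we get $\xi_j,\xi_{j+1}\lesssim1$. This proves (1). It also gives $N_j\lesssim E$, so that with $W=W_j$, $a=a_j$ and $b=b_j$,
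\begin{equation}\label{eq:zb}
\|z-b(a)\|\lesssim\eps^{1/2}\sqrt E .
\end{equation}

\emph{Proof of (2).} We have $\|\Phi(\beta^2)-\beta^2\|_1\le Cm\|\beta\|\|\nabla\beta\|$. Hence by \eqref{eq:inv},
\[
\|(1-\Pi)\beta\|^2\le\Tr\big(\Phi(1-\Pi)\beta^2\big)+Cm\|\beta\|\|\nabla\beta\|\le\tfrac1{100}\|\beta\|^2+Cm\|\beta\|\|\nabla\beta\| .
\]
Thus $\|\beta-\Pi\beta\Pi\|\le\frac12\|\beta\|+Cm\|\nabla\beta\|$. Finally, $\|\beta-\Phi\beta\|\le Cm\|\nabla\beta\|$.

\emph{Proof of (3).} For $|\zeta|=1$, the matrices $W_\zeta=1+(\zeta-1)W$ and $a_\zeta=1+(\zeta-1)a$ are contractions. Fix $\zeta,\zeta'$, put $Z_0=\Phi(\Pi X\Pi)$, and define
\[
Z_{i+1}=\Phi(W_\zeta Z_i)\quad(0\le i<D),\qquad Z_{i+1}=\Phi(Z_iW_{\zeta'})\quad(D\le i<2D).
\]
All $Z_i$ have norm at most $\|X\|$. Since $W=\Pi W\Pi$ and $\|h^{1/2}\Pi\|_\infty\le\eps^{15}$, multiplying a matrix $A$ on either side by $W_\zeta$ or by $W$ increases $[A]$ by at most $2\eps^{15}\|A\|$. Also $[\Pi X\Pi]\le2\eps^{15}\|X\|$. As $Dm\eps^3$ is small, parts (2) and (1) of Lemma \ref{lem:smooth} give
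\begin{equation}\label{eq:class}
[Z_i]+\|\nabla Z_i\|\le C\eps^{13}\|X\|\qquad(0\le i\le2D).
\end{equation}
For $i<D$, Lemma \ref{lem:smooth}(3) shows that $Z_{i+1}$ differs from $\Phi(W_\zeta)Z_i$ by $\lesssim\eps^{13}\|X\|$. Furthermore,
\[
\Phi(W)Z_i-aZ_i=(1-\Pi')\Phi(W)Z_i+\Pi'\Phi(W)(1-\Pi')Z_i .
\]
We have $\|(1-\Pi')A\|\le m^{3/2}[A]$ for every $A$. Apply this to $Z_i$, and to $\Phi(WZ_i)$, which approximates $\Phi(W)Z_i$. We obtain $\|Z_{i+1}-a_\zeta Z_i\|\lesssim\eps^{13}\|X\|$. The same holds on the right for $i\geq D$. These errors add up, so
\[
\|Z_{2D}-a_\zeta^DZ_0a_{\zeta'}^D\|\lesssim\eps^{11}\|X\| .
\]
The seminorm $|A|=\|\nabla A\|+\|f^{1/2}A\|$ is bounded both by $C\|A\|$ and by $\|\nabla A\|+[A]$. Hence $|a_\zeta^DZ_0a_{\zeta'}^D|\lesssim\eps^{11}\|X\|$. By Fourier inversion, $b(a)=\sum_{\zeta^{D+1}=1}c_\zeta a_\zeta^D$ with $|c_\zeta|\le1$. Therefore $|b(a)Z_0b(a)|\lesssim\eps^7\|X\|$. Since $\|Z_0\|_\infty\le1$, the claim follows from \eqref{eq:zb}.
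\end{proof}

\section{Powering a connection}\label{sec:power}

From now on we transport by the contractions $U^z_{xx'}=zU_{xx'}z$ between the spaces $zV_x$, and write $U^z_\gamma$ for their product along a path. The empty path gives $z$. By \eqref{eq:stokes} and Proposition \ref{prop:cut}(1), paths of length at most $k$ with the same ends satisfy
\begin{equation}\label{eq:stokesz}
\|U^z_\gamma-U^z_{\gamma'}\|\lesssim O_k(\sqrt E).
\end{equation}
Call $A=U^z_\gamma-U^z_{\gamma'}$ a \emph{local defect} if the two paths have length at most two. Let $g\in M_n$ be the sum of $AA^*$ over all local defects modulo $\Gamma$. Then $AA^*\le g$ and $A^*A\le g$ for each local defect, $\|g\|_\infty\le C$, and $\|g\|^2\le C\Tr g\lesssim E$. Put
\[
\psi(\gamma)=U^z_\gamma\,g\,(U^z_\gamma)^*\ \geq0 .
\]

\subsection{Expansion along geodesics}

Let $\beta_t(x)$ be the average of $\psi(\gamma)$ over the ascending geodesics of length $t$ from $x$, or over the descending ones. This is a matrix-valued version of the geodesic operators of \cite[§3.2]{KP}.

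\begin{prop}\label{prop:mix}
For $r/8\le t\le r$ and every vertex $x$, we have $\|\beta_t(x)\|^2\lesssim\eps^{1/2}E$.
\end{prop}

\begin{proof}
The two cases are identical, and we treat the ascending one. We first show that for all $t\le r$,
\begin{equation}\label{eq:low}
\|\Pi\Phi(\beta_t(x))\Pi\|^2\lesssim\eps^{1/2}E .
\end{equation}
The left side equals $\langle\beta_t(x),Z\rangle$, where $Z=z\Phi(\Pi\Phi(\beta_t(x))\Pi)z$. Proposition \ref{prop:cut}(3) gives $\|\nabla Z\|+\|f^{1/2}Z\|\lesssim\eps^{1/2}\sqrt E$. Since $Z=zZz$, we have $\|(U^z_\gamma)^*ZU^z_\gamma-Z\|\le Ct\|\nabla Z\|$ for paths of length $t$. So $\langle\beta_t(x),Z\rangle$ differs from $\langle g,Z\rangle$ by $\lesssim\eps^{1/2}E$. For paths of length at most two we have $\|U^z_\gamma Z-U_\gamma Z\|\le C\|\nabla Z\|$, so a local defect satisfies $\|A^*Z\|\le C\|\nabla Z\|+\|f^{1/2}Z\|$. Hence $|\langle g,Z\rangle|\le\sum_A\|A\|\|A^*Z\|\lesssim\eps^{1/2}E$, proving \eqref{eq:low}.

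For an ascending edge $e$ of $Y$, let $b_t(e)$ be the average of $\psi$ over the geodesics of length $t$ which begin with $e$, and let $B_t=\sum_e\|b_t(e)\|^2$. By Fact \ref{fact:geo},
\[
b_{t+1}(e)=zU_e\bar b_t(e)U_e^*z,
\]
where $\bar b_t(e)$ is the average of $b_t$ over the geodesic continuations of $e$. The non-incidence graph of lines and hyperplanes in $\mathbb F_q^d$ is regular and connected. So the passage from $b_t$ to $\bar b_t$ decreases the sum of squared norms by at least $c\sum_e\|b_t(e)-\beta_t(x_e)\|^2$, where $x_e$ is the origin of $e$. The compression by $z$ decreases it further by $\sum_e\|U_e\bar b_t(e)U_e^*-b_{t+1}(e)\|^2$. Writing $\eta^2=B_t-B_{t+2}$, we find that for every ascending edge $e=(x,x')$,
\begin{equation}\label{eq:zig}
\|b_{t+1}(e)-\beta_{t+1}(x)\|\le C\eta,\qquad\|\beta_{t+1}(x)-U_e\beta_t(x')U_e^*\|\le C\eta .
\end{equation}

Let $\beta=\beta_{t+1}(x)$. The vertices of $\B$ of two given types span a connected graph, since any two chambers are joined by a gallery. So every generator $e$ of $\Gamma$ is represented by a fixed loop $w$ at $x$ which crosses ascending edges alternately forwards and backwards. By \eqref{eq:zig}, $\|\Ad(U_w)\beta-\beta\|\le C\eta$. Since $z\le\Pi'$, we also have
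\[
\|\Ad(U_w)\beta-\Ad(U_e)\beta\|\le2\|f^{1/2}\beta\|\le2m^{-3/2}\|\beta\| .
\]
Thus $\|\nabla\beta\|\le C\eta+Cm^{-3/2}\|\beta\|$. Insert this in Proposition \ref{prop:cut}(2), absorb the last term, and use \eqref{eq:low} and \eqref{eq:zig}. For $1\le t<r$ we get
\[
B_{t+2}\le B_{t+1}\le Cm^2(B_t-B_{t+2})+Cm^C\eps^{1/2}E .
\]
As $B_1\lesssim E$, it follows that $B_t\lesssim(e^{-ct/m^2}+\eps^{1/2})E$ for $t\le r$. For $t\geq m^4$ the first term is smaller than the second.
\end{proof}

\subsection{Paths in the links of the power-complex}

We need the same estimate for paths in the cube \eqref{eq:cube}, where the geodesics are far from uniformly distributed.

\begin{defn}
Let $a\in\{1,2,3\}$. A lattice path in $\{0,\dots,r\}^3$ which starts at the corner $re_a$ is \emph{admissible} if it ends with a straight segment of length at least $3r/8$ of one of the following kinds.
\begin{enumerate}
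\item[($+$)] It increases a coordinate $b\ne a$, and $i_b=0$ on the preceding part of the path.
\item[($-$)] It decreases a coordinate $b$ from the value $r$, and for some $b'\notin\{a,b\}$ we have $i_{b'}=r$ on the segment and $i_b\ge i_{b'}$ on the preceding part.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem:adm}
Let $\ell_1,\ell_2,\ell_3$ be independent with law $\nu_x$, and let $\gamma$ be the image under $\Lambda_x$ of an admissible path starting at $re_a$. Then
\[
\Ex_{\ell_a}\big\|\Ex[\psi(\gamma)\mid\ell_a]\big\|^2\lesssim\eps^{1/2}E .
\]
\end{lem}

\begin{proof}
Let $x=[L]$, let $v_i$ generate $L\cap\ell_i$, and let $L'$ be the intersection of $L$ with the span of the lines. Almost surely $L'$ has rank three. Let $\tau$ be minimal with $\varpi^\tau L'\subset\sum\cO v_i$. If $\tau>r/8$, then some $v_i$ is congruent modulo $\varpi^{r/8}$ to a combination of the other two. This has probability $O(q^{-r/8})$, so by Jensen's inequality it contributes $\lesssim\eps E$. Fix now a triple with $\tau\le r/8$.

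Since $d\geq4$, we can write $L=L'\oplus L''$ with $L''\neq0$. Let $w$ be a basis vector of $L''$. Let $\lambda_1,\lambda_2,\lambda_3$ be the functionals dual to the $v_i$ which vanish on $L''$, so that $\lambda_i(L)\subset\varpi^{-\tau}\cO$. Consider the $\sigma$-th step of the last segment, for $r/8<\sigma\le3r/8$, and the transvection
\[
1+\varpi^{\sigma-1}w\otimes\lambda_b\quad\text{in case }(+),\qquad1+\varpi^{\sigma-1}v_b\otimes\lambda_{b'}\quad\text{in case }(-).
\]
It preserves $L$ and $\ell_a$. Applying it to the generators in \eqref{eq:cube} shows that it fixes all vertices of $\gamma$ before this step. It moves the next vertex. Indeed, in case $(+)$ this lattice does not contain $\varpi^{-1}w$. In case $(-)$ it does not contain $\varpi^{\sigma-1-r}v_b$, since $\lambda_b$ maps it into $\varpi^{\sigma-r}\cO$.

The last segment of $\gamma$ is a geodesic $(y_0,\dots,y_t)$, as the quotient of its two end lattices is cyclic. Let $H_i\le G$ be the compact group fixing $x$, $\ell_a$, and all vertices of $\gamma$ up to $y_i$. We have shown that $H_{i+1}\ne H_i$ for at least $r/8$ indices $i\le t-r/8$. Put $\gamma_i=(y_i,\dots,y_t)$ and, with invariant probability measures,
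\[
N_i=\int_{\Gamma\backslash G}\Big\|\int_{H_i}\psi(uk\gamma_i)\,dk\Big\|^2du .
\]
The law of the lines is invariant under the stabilizer of $x$, and transport along the initial part of $\gamma$ is a contraction. So by Jensen's inequality, the quantity in the lemma, averaged over $x\in Y(0)$, is at most the mean of $N_0$ over the triples, up to the error above. Since $Y$ is finite, it suffices to bound $N_0$.

Expand $N_i$ as an integral over $k,k'\in H_i$. The pairs with $ky_{i+1}=k'y_{i+1}$ contribute at most $N_{i+1}/[H_i:H_{i+1}]$, since their common first edge acts by a contraction. For any other pair, $k\gamma_i$ and $k'\gamma_i$ are geodesics with a common origin and different first edges, and $G$ is transitive on such pairs. Hence $\int\langle\psi(uk\gamma_i),\psi(uk'\gamma_i)\rangle\,du$ is the average of $\langle\psi(\gamma'),\psi(\gamma'')\rangle$ over all such pairs $\gamma',\gamma''$ modulo $\Gamma$. These form at least half of all pairs of geodesics with a common origin, and all the inner products are nonnegative. Therefore
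\[
N_i\le\frac{N_{i+1}}{[H_i:H_{i+1}]}+2\max_y\|\beta_{t-i}(y)\|^2 .
\]
Using this for $i\le t-r/8$, Proposition \ref{prop:mix} gives $N_0\lesssim2^{-r/8}\|g\|^2+r\eps^{1/2}E$.
\end{proof}

\subsection{The power of a connection}

Let $y_x(\ell)=[L+\varpi^{-r}(L\cap\ell)]$, a vertex of the link of $x=[L]$ in the power-complex. Let $\mathcal H_x$ be the space of $L^2(\nu_x)$-sections $\ell\mapsto\xi(\ell)\in zV_{y_x(\ell)}$. The group $\Gt$ acts on $\bigsqcup\mathcal H_x$, and everything below is equivariant.

Denote by $b^+$ and $b^-$ the unit steps of the cube in the coordinate $b$. Let $K_x(\ell_1,\ell_2)$ be the transport $U^z$ along the path $(2^+)^r(1^-)^r$ from $y_x(\ell_1)$ to $y_x(\ell_2)$. This kernel defines a self-adjoint contraction $K_x$ of finite rank on $\mathcal H_x$. For equal or adjacent $x,x'$, let $M_{xx'}(\ell)$ be the transport along the path $(y_x(\ell),y_{x'}(\ell))$. It defines an operator $M_{xx'}\colon\mathcal H_{x'}\to\mathcal H_x$ of norm $O(1)$.

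Call an operator $A$ \emph{negligible} if $\|A\|^2\lesssim E$ and $\|A\|_4^4\lesssim\eps^{1/2}E$, and write $A\approx A'$ if $A-A'$ is negligible. A sum of $r^{O(1)}$ negligible operators is negligible. For a kernel, this notion is unaffected by replacing $\nu_x$ with $\nu_{x'}$.

\begin{lem}\label{lem:ident}
Let $x,x',x''$ lie in a common simplex.
\begin{enumerate}
\item $K_x\varphi K_x\approx K_x$ for every function $0\le\varphi\le C$ with $\int\varphi\,d\nu_x=1$.
\item The kernel $K_x(\ell_1,\ell_2)M_{xx'}(\ell_2)-M_{xx'}(\ell_1)K_{x'}(\ell_1,\ell_2)$ is negligible.
\item $M_{xx'}M_{x'x''}K_{x''}\approx M_{xx''}K_{x''}$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider a kernel
\[
k(\ell_1,\ell_3)=\int U^z_\gamma\,A\,U^z_{\gamma'}\,\varphi(\ell_2)\,d\nu_x(\ell_2),
\]
where $A$ is a local defect. Clearly $\|k\|^2\lesssim E$. Jensen's inequality, applied to $k^*k$ as an average over the rows of $k$, gives
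\[
\|k\|_4^4\le\Ex_{\ell_1}\big\|\Ex_{\ell_3}k(\ell_1,\ell_3)k(\ell_1,\ell_3)^*\big\|^2\le C\,\Ex_{\ell_1}\big\|\Ex[\psi(\gamma)\mid\ell_1]\big\|^2 .
\]
By Lemma \ref{lem:adm}, $k$ is negligible if $\gamma$ is admissible. Taking adjoints, the same is true if the reverse of $\gamma'$ is admissible. The argument also applies to kernels which involve only two lines.

(1) The product $K_x(\ell_1,\ell_2)K_x(\ell_2,\ell_3)$ is the transport along the first of the following paths, and $K_x(\ell_1,\ell_3)$ is the transport along the last:
\begin{align*}
(2^+)^r(1^-)^r(3^+)^r(2^-)^r&\ \to\ (2^+)^r(3^+)^r(1^-)^r(2^-)^r\\
&\ \to\ (3^+)^r(2^+)^r(1^-)^r(2^-)^r\ \to\ (3^+)^r(1^-)^r .
\end{align*}
In the first stage we slide the steps $3^+$, one at a time, across $(1^-)^r$. In the second we slide them across $(2^+)^r$. In the third we slide the steps $2^+$, one at a time, across $(1^-)^r$, and cancel each against a step $2^-$. Each of these $O(r^2)$ moves changes the transport by a term $U^z_\gamma AU^z_{\gamma'}$. For the exchanges of two steps the paths are as follows, where $0\le i<r$ and $*$ stands for an exponent between $0$ and $r$:
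\[
\begin{array}{c|l|l}
\text{stage}&\gamma\text{, from }(r,0,0)&\text{reverse of }\gamma'\text{, from }(0,0,r)\\\hline
1&(2^+)^r(3^+)^*(1^-)^i&(2^+)^r(3^-)^*(1^+)^{r-1-i}\\
2&(3^+)^*(2^+)^i&(2^+)^r(1^+)^r(3^-)^*(2^-)^{r-1-i}\\
3&(3^+)^r(2^+)^*(1^-)^i&(2^+)^*(1^+)^{r-1-i}
\end{array}
\]
Each entry is admissible when its last segment is long enough. For the three segments of kind $(-)$ take $b'=2,1,3$ respectively. In each row one of the two last segments is long enough. For a cancellation, $\gamma=(3^+)^r(2^+)^*(1^-)^r$ is admissible.

(2) Slide the step from $\Lambda_x$ to $\Lambda_{x'}$ from the end of $(2^+)^r(1^-)^r$ to its beginning. Here $\gamma$ lies in $\Lambda_x$ and $\gamma'$ lies in $\Lambda_{x'}$. The path $\gamma$ and the reverse of $\gamma'$, which starts at $(0,r,0)$, are either $(2^+)^r(1^-)^i$ and $(1^+)^{r-1-i}$, or $(2^+)^i$ and $(1^+)^r(2^-)^{r-1-i}$. Again one of the two is admissible.

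(3) The difference is a local defect followed by $K_{x''}(\ell_1,\ell_2)$, whose reversed path $(1^+)^r(2^-)^r$ is admissible.
\end{proof}

\begin{thm}\label{thm:power}
There is a connection $U'$ which is $O_m(\sqrt E)$-close to $U$, and whose curvature satisfies $\|\Theta'\|^2\lesssim E$ and $\|\Theta'\|_4^4\lesssim\eps^{1/2}E$.
\end{thm}

\begin{proof}
Put $Q_{xx'}=M_{xx'}K_{x'}$, so that $Q_{xx}=K_x$. The kernels of $Q_{x'x}^*$ and $Q_{xx'}$ with respect to $\nu_{x'}$ are the two terms in Lemma \ref{lem:ident}(2), so $Q_{x'x}^*\approx Q_{xx'}$. With $\varphi=d\nu_{x'}/d\nu_{x''}$, parts (2), (1) and (3) of that lemma give in turn
\[
Q_{xx'}Q_{x'x''}\approx M_{xx'}M_{x'x''}K_{x''}\varphi K_{x''}\approx M_{xx'}M_{x'x''}K_{x''}\approx Q_{xx''} .
\]
Let $P_x=\one[K_x>\frac12]$. Since $|P_x-K_x|\le2|K_x^2-K_x|$, we have $P_x\approx K_x$. Hence $\widehat Q=P_xQ_{xx'}P_{x'}$ satisfies $\widehat Q\approx Q_{xx'}$ and $\widehat Q\widehat Q^*\approx P_x$. In particular
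\[
\rank P_x-\rank P_{x'}\le\|P_x-\widehat Q\widehat Q^*\|_4^4\lesssim\eps^{1/2}E .
\]
As $Y$ is connected, we can choose equivariantly subprojections $P'_x\le P_x$ of a common rank, with $P'_x\approx P_x$. Let $V'_x$ be their ranges. For one orientation of each edge, let $U'_{xx'}$ be an equivariantly chosen unitary factor in the polar decomposition of $P'_xQ_{xx'}P'_{x'}\colon V'_{x'}\to V'_x$. Then $U'_{xx'}\approx Q_{xx'}$ for both orientations, and so the curvature of $U'$ is negligible.

Define $J^0_x\colon V_x\to\mathcal H_x$ by $(J^0_xv)(\ell)=U^z_\gamma v$, where $\gamma$ is the geodesic from $y_x(\ell)$ to $x$. By \eqref{eq:stokesz}, the three operators
\[
J_x^{0*}J^0_x-z,\qquad J^0_xJ_x^{0*}-K_x,\qquad M_{xx'}J^0_{x'}-J^0_xU^z_{xx'}
\]
have Hilbert--Schmidt norm $O_m(\sqrt E)$. So does $1-z$, by Proposition \ref{prop:cut}(1), and hence so does $P'_xJ^0_x-J_x^0$. Thus the contractions $J_x=P'_xJ^0_x$ show that $U'$ is $O_m(\sqrt E)$-close to $U$.
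\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Linear correction}

\begin{lem}\label{lem:linear}
Every connection $U$ is $C\|\Theta\|$-close to a connection $U'$ with
\[
\|\Theta'\|\le(1-c)\|\Theta\|+C\|\Theta\|_4^2,\qquad\|\Theta'\|_4\le C\|\Theta\|_4 .
\]
\end{lem}

\begin{proof}
Consider equivariant cochains which assign to a simplex an endomorphism of the fiber at its first vertex. The coboundary $\delta$ is given by the usual formula, with $\Ad U_{x_0x_1}$ applied to the face opposite to $x_0$. The holonomy $H=1+\Theta$ satisfies the Bianchi identity
\[
\Ad(U_{x_0x_1})\big(H(x_1x_2x_3)\big)\,H(x_0x_1x_3)=H(x_0x_1x_2)\,H(x_0x_2x_3),
\]
so $\|\delta\Theta\|\le C\|\Theta\|_4^2$. The skew-hermitian part $\Xi$ of $\Theta$ equals $\Theta+\frac12\Theta^*\Theta$, and therefore also $\|\delta\Xi\|\le C\|\Theta\|_4^2$.

Lift the second identity of Fact \ref{fact:sos} to words. For words $w,w'$ which are equal in $\Gamma$, \eqref{eq:stokes} and H\"older's inequality give $\|(\Ad U_w-\Ad U_{w'})X\|\le C\|\Theta\|_4\|X\|_4$. Hence
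\[
\|\delta^*\Xi\|^2\ge\kappa\|\Xi\|^2-C\|\Theta\|_4^2\|\Xi\|-C\|\Theta\|_4^4 .
\]
Let $\alpha=-c_0\delta^*\Xi$, where the constant $c_0$ satisfies $c_0\|\delta\|_{\mathrm{op}}^2\le1$. Then $\|\Xi+\delta\alpha\|^2\le\|\Xi\|^2-c_0\|\delta^*\Xi\|^2$, so
\[
\|\Xi+\delta\alpha\|\le(1-c)\|\Theta\|+C\|\Theta\|_4^2 .
\]
The cochain $\alpha$ is skew-hermitian, and $\|\alpha\|_p\le C\|\Theta\|_p$. Put $U'_{xx'}=e^{\alpha(xx')}U_{xx'}$ on edges ordered by type. Expanding the exponentials gives $\|\Theta'-\Theta-\delta\alpha\|\le C\|\Theta\|_4^2$ and $\|\Theta'\|_4\le C\|\Theta\|_4$.
\end{proof}

\begin{thm}\label{thm:flat}
Every connection $U$ is $C\sqrt{E(U)}$-close to a flat connection.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:power}, and then Lemma \ref{lem:linear} $k$ times. The resulting connection is $O_{m,k}(\sqrt E)$-close to $U$, and for a constant $C_1\geq2$ its curvature has norm
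\[
\lesssim\big((1-c)^k+C_1^k\eps^{1/4}\big)\sqrt E .
\]
Take the largest $k$ with $C_1^k\le\eps^{-1/8}$. The expression in parentheses is then exponentially small in $m$. So we can fix $m$, depending only on $\Gamma$, such that the curvature has norm at most $\frac12\sqrt E$.

Repeating this gives connections whose curvature tends to zero, and which are all $C\sqrt E$-close to $U$. Their dimensions are bounded by $n+CE$. By compactness, a subsequence converges, together with the maps $J_x$, to a flat connection.
\end{proof}

\subsection{From connections to representations}\label{subsec:end}

Let now $\Gamma$ and $\pi$ be as in the main theorem, and put $E=E(\pi)$. The group $\Gamma$ is residually finite and has finitely many conjugacy classes of torsion elements. So it has a torsion-free, type-preserving subgroup $\Gamma_0$ of finite index. Let $\Gt_0$ be its preimage in $\Gt$. Choosing a word for each element of $\Gamma$, extend $\pi$ to a $\mathbb T$-equivariant map on $\Gt$. It satisfies $\|\pi(u)\pi(u')-\pi(uu')\|=O_{u,u'}(\sqrt E)$.

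Choose representatives for the $\Gamma_0$-orbits of vertices, put $V_x=\mathbb C^n$ for each of them, and define the other fibers by translation. In each orbit of edges choose one edge $(x,ux')$, with $x,x'$ representatives and $u\in\Gt_0$, and set $U_{x,ux'}(uv)=\pi(u)v$. This defines a connection for $\Gamma_0$ with $E(U)\le CE$. Theorem \ref{thm:flat} provides a flat connection close to it. Its holonomy is a representation $\rho_0$ of $\Gt_0$ in which $\mathbb T$ acts by scalars, and we have a contraction $J$ with
\[
\|1-J^*J\|=O(\sqrt E),\qquad\|\rho_0(u)J-J\pi(u)\|=O_u(\sqrt E).
\]
Let $\rho_1$ be the representation of $\Gt$ induced from $\rho_0$, and for coset representatives $u_i$ put
\[
J_1v=[\Gamma:\Gamma_0]^{-1/2}\sum\nolimits_iu_i\otimes J\pi(u_i^{-1})v .
\]
Then $\|1-J_1^*J_1\|$ and $\|\rho_1(s)J_1-J_1\pi(s)\|$, for $s\in S$, are $O(\sqrt E)$.

It follows that $J_1J_1^*$ is within $O(\sqrt E)$ of a projection, and commutes with each $\rho_1(s)$ up to $O(\sqrt E)$. By property (T), applied to $\Ad\rho_1$, it is within $O(\sqrt E)$ of an invariant hermitian operator. Rounding the spectrum of the latter gives an invariant projection $P$ with $\|P-J_1J_1^*\|=O(\sqrt E)$. Let $\rho$ be the restriction of $\rho_1$ to the range of $P$, and let $N=\rank P$. The map $PJ_1$ is unitary, and intertwines $\pi$ with $\rho$, up to $O(\sqrt E)$. Hence $|N-n|=O(E)$, and $PJ_1$ is within $O(\sqrt E)$ of an isometry or a coisometry. In a basis where this map is the standard one, $\rho$ satisfies the conclusions of the main theorem. \qed

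\section{Central extensions and hyperlinearity}\label{sec:app}

A group is \emph{hyperlinear} if it embeds in the unitary group of a tracial ultraproduct of matrix algebras.

\begin{cor}\label{cor:rf}
Let $\widehat\Gamma$ be a central extension of a cocompact lattice $\Gamma\le PGL_d(F)$, $d\geq4$, by a finite group $A$. If $\widehat\Gamma$ is hyperlinear, then it is residually finite.
\end{cor}

\begin{proof}
As $\Gamma$ is residually finite, it is enough to detect each $1\ne a\in A$ in a finite quotient. Embed $\widehat\Gamma$ in an ultraproduct. Some character $\phi$ of $A$ with $\phi(a)\ne1$ has a nonzero spectral projection, and this projection commutes with $\widehat\Gamma$. Compress to it and lift the generators. This gives maps $\pi\colon S\to U(n)$ with $E(\pi)/n$ arbitrarily small, for the extension $\Gt$ defined by $\phi$. The main theorem then yields a representation of $\widehat\Gamma$ of finite positive dimension in which $a$ acts as $\phi(a)$. Finitely generated linear groups are residually finite, so $a$ survives in a finite quotient.
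\end{proof}

For an example, let $d\geq4$, let $p\equiv1\pmod4$ be a prime, and let $\mathbf G$ be the special unitary group of the standard hermitian form on $\mathbb Q(i)^d$. Then $\mathbf G(\mathbb Z[1/p])$ is a cocompact lattice in $\mathbf G(\mathbb Q_p)=SL_d(\mathbb Q_p)$. A torsion-free subgroup $\Gamma$ of finite index in it embeds as a cocompact lattice in $PGL_d(\mathbb Q_p)$. Write $\mathbb A_f$ for the finite adeles and $\mathbb A_f^p$ for those away from $p$. We use three known results.

\begin{fact}\label{fact:arith}\leavevmode
\begin{enumerate}
\item The Hilbert symbol defines a topological central extension $\widehat G$ of $SL_d(\mathbb Q_p)$ by $\mu_{p-1}$, whose class in $H^2(SL_d(\mathbb Q_p),\mathbb T)$ has order $p-1$ \cite{Mat}.
\item Every subgroup of finite index in $\mathbf G(\mathbb Z[1/p])$ is a congruence subgroup \cite[§9.5]{PlR}, \cite{PR}.
\item The kernel of the restriction $H^2(\mathbf G(\mathbb A_f),\mathbb T)\to H^2(\mathbf G(\mathbb Q),\mathbb T)$ has order at most two \cite{PR}.
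\end{enumerate}
\end{fact}

\begin{cor}\label{cor:hyp}
The preimage $\widehat\Gamma$ of $\Gamma$ in $\widehat G$ is a finitely presented group which is not hyperlinear.
\end{cor}

\begin{proof}
By Corollary \ref{cor:rf} it suffices to show that $\widehat\Gamma$ is not residually finite. The argument is Deligne's \cite{Del}. Suppose that it is residually finite. Then some subgroup of finite index in $\Gamma$ lifts to $\widehat G$. Any two such lifts agree on a subgroup of finite index, and $\mathbf G(\mathbb Q)$ commensurates $\Gamma$. So these lifts form a basis of identity neighborhoods for a group topology on the preimage of $\mathbf G(\mathbb Q)$.

By Fact \ref{fact:arith}(2) and strong approximation, the completion is a central extension of $\mathbf G(\mathbb A_f^p)$ by $\mu_{p-1}$. It agrees with $\widehat G$ over $\mathbf G(\mathbb Q)$. The difference of the two extensions is a class on $\mathbf G(\mathbb A_f)$ which vanishes on $\mathbf G(\mathbb Q)$, and whose restriction to $\mathbf G(\mathbb Q_p)$ has order $p-1\geq4$. This contradicts Fact \ref{fact:arith}(3).
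\end{proof}

\begin{thebibliography}{DGLT20}
\bibitem[BL20]{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020).
\bibitem[BN20]{BN} U. Bader and P. Nowak, \emph{Group algebra criteria for vanishing of cohomology}, J. Funct. Anal. 279 (2020).
\bibitem[BS25]{BS} U. Bader and R. Sauer, \emph{Higher property T and below-rank phenomena of lattices}, arXiv:2511.20192.
\bibitem[Cas74]{Cas} W. Casselman, \emph{On a $p$-adic vanishing theorem of Garland}, Bull. Amer. Math. Soc. 80 (1974).
\bibitem[Con76]{Con} A. Connes, \emph{Classification of injective factors}, Ann. of Math. 104 (1976).
\bibitem[DD24]{DD} Y. Dikstein and I. Dinur, \emph{Coboundary and cosystolic expansion without dependence on dimension or degree}, APPROX/RANDOM 2024.
\bibitem[Del78]{Del} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).
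\bibitem[DGLT20]{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky and A. Thom, \emph{Stability, cohomology vanishing, and nonapproximable groups}, Forum Math. Sigma 8 (2020).
\bibitem[DM22]{DM} I. Dinur and R. Meshulam, \emph{Near coverings and cosystolic expansion}, Arch. Math. 118 (2022).
\bibitem[Dog23]{Dog} A. Dogon, \emph{Flexible Hilbert--Schmidt stability versus hyperlinearity for property (T) groups}, Math. Z. 305 (2023).
\bibitem[DOT19]{DOT} M. De Chiffre, N. Ozawa and A. Thom, \emph{Operator algebraic approach to inverse and stability theorems for amenable groups}, Mathematika 65 (2019).
\bibitem[FL24]{FL} M. Fr\k{a}czyk and B. Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510.
\bibitem[Gar73]{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).
\bibitem[GH17]{GH} W. T. Gowers and O. Hatami, \emph{Inverse and stability theorems for approximate representations of finite groups}, Sb. Math. 208 (2017).
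\bibitem[GO22]{GO} Z. Grinbaum-Reizes and I. Oppenheim, \emph{Curvature criterion for vanishing of group cohomology}, Groups Geom. Dyn. 16 (2022).
\bibitem[Gro10]{Gro} M. Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. 20 (2010).
\bibitem[GT24]{GT} L. Gohla and A. Thom, \emph{High-dimensional expansion and soficity of groups}, arXiv:2403.09582.
\bibitem[ISW20]{ISW} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological obstructions to lifting properties for full C*-algebras of property (T) groups}, Geom. Funct. Anal. 30 (2020).
\bibitem[KP19]{KP} T. Kaufman and O. Parzanchevski, \emph{Free flags over local rings and powering of high dimensional expanders}, arXiv:1909.02473.
\bibitem[Kun16]{Kun} G. Kun, \emph{On sofic approximations of Property (T) groups}, arXiv:1606.04471.
\bibitem[Laf08]{Laf} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).
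\bibitem[Mat69]{Mat} H. Matsumoto, \emph{Sur les sous-groupes arithm\'etiques des groupes semi-simples d\'eploy\'es}, Ann. Sci. \'Ecole Norm. Sup. 2 (1969).
\bibitem[Oza16]{Oza} N. Ozawa, \emph{Noncommutative real algebraic geometry of Kazhdan's property (T)}, J. Inst. Math. Jussieu 15 (2016).
\bibitem[PlR94]{PlR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.
\bibitem[PR96]{PR} G. Prasad and A. Rapinchuk, \emph{Computation of the metaplectic kernel}, Publ. Math. IH\'ES 84 (1996).
\end{thebibliography}
\end{document}
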